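\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\p}[1]{\left( #1 \right)}
\DeclareMathOperator{\e}{\mathrm{e}}

\title{The sum of digits in sums of three squares and in roots of quadratic
congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the sum of digits of $z$ is uniformly distributed in residue
classes as $(x,y,z)$ runs through the integer solutions of $x^2+y^2+z^2=n$,
where $n\not\equiv 7\bmod 8$ is large and squarefree. The solutions belonging
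to each class are equidistributed on the sphere. We also prove that the sum of
digits of the roots of a congruence $z^2\equiv n\bmod d$, with $n$ fixed and
$d$ varying, is uniformly distributed in residue classes.
\end{abstract}

\section{Introduction}

Let $s_q(z)$ be the sum of the digits of $z$ in base $q$.
Gelfond~\cite{G68} showed that $s_q$ is uniformly distributed modulo $M$ along
every arithmetic progression, provided that $\gcd(M,q-1)=1$. The case $q=M=2$
concerns the Thue--Morse sequence. One expects the same behavior on other sets
defined by arithmetic conditions, and Mauduit and Rivat~\cite{MR09,MR10}
confirmed this for the squares and for the primes.

Thuswaldner and Tichy~\cite{TT05} brought digital conditions into Waring's
problem. Using the circle method, they represented every large integer as a sum
of $2^k+1$ many $k$-th powers of integers whose sums of digits lie in
prescribed residue classes. For squares this requires five variables. We do not
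know of an earlier result for three squares, even with a condition on only one
variable.

The integer points on the sphere $x^2+y^2+z^2=n$ are equidistributed, by a
theorem of Duke~\cite{D88} that builds on work of Iwaniec~\cite{I87}. The same
methods allow congruence conditions modulo a small power of $n$, see Blomer and
Br\"udern~\cite{BB05}. This controls a small proportion of the digits of $z$,
at the two ends of the expansion, whereas $s_q(z)\bmod M$ depends on all of
them.

Another approach is to write the number of representations of $n-z^2$ by two
squares as a sum over divisors $d$. This leads to the progressions
$z^2\equiv n\bmod d$, where $z$ and $d$ both range up to $N=\sqrt n$.
Improving on work of Fouvry and Mauduit~\cite{FM96}, Spiegelhofer~\cite{S20}
proved that the Thue--Morse sequence has level of distribution $1$, and
Toumi~\cite{T25} extended this to all bases. These theorems cover
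$d\leq N^{1-\varepsilon}$. For the remaining moduli the progressions may
consist of a single term, and the trivial bound for their contribution exceeds
the main term by a factor of roughly $\varepsilon\log N$. The difficulty is
more pronounced for the roots $0\leq z<d$ of a fixed quadratic congruence, whose
equidistribution is due to Hooley~\cite{H63,H64}. There every progression has
exactly one term.

In this article we solve both problems. We show that the two counting functions
can be approximated in mean by divisor sums involving only
$d\leq N^{1-\varepsilon}$. The approximation comes from oscillations among the
divisors of the smooth part of $n-z^2$. Measuring such oscillations by
Plancherel's formula is an idea from the theory of Hooley's
$\Delta$-function~\cite{H79,HT88}; divisors weighted by a character were
studied by de la Bret\`eche and Tenenbaum~\cite{BT12}. We combine it with an
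estimate of Duke, Friedlander and Iwaniec~\cite{DFI12} for Weyl sums.

For uniformity in $n$ we use the zero-free half-plane $\mathrm{Re}\,s>7/8$ for
Dirichlet $L$-functions, obtained in the recent preprint~\cite{O26}. Any fixed
half-plane $\mathrm{Re}\,s>1-\delta$ would serve equally well. The theorem on
quadratic congruences does not depend on that preprint.

We write $\e(x)=\exp(2\pi ix)$ and
$\widehat\Phi(t)=\int\Phi(u)\exp(-itu)\,\mathrm du$. The letter $p$ denotes a
prime, $\tau$ is the divisor function, $\chi$ is the nonprincipal character
modulo $4$, and $\chi_n$ is the Kronecker symbol $\p{\frac{4n}{\cdot}}$.
Implied constants are absolute unless another dependence is indicated.

\section{The main results}

We fix integers $q,M\geq 2$ with $\gcd(M,q-1)=1$, and an integer $\alpha$. Let
$r_3(n)$ be the number of integer solutions of $x^2+y^2+z^2=n$, and let $\mu$
be the rotation invariant probability measure on the unit sphere.

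\begin{theorem}\label{thm:sphere}
Let $\Omega$ be a subset of the unit sphere whose boundary has measure zero. As
$n\to\infty$ through the squarefree integers $n\not\equiv 7\bmod 8$, the number
of $(x,y,z)\in\ZZ^3$ such that
\[
x^2+y^2+z^2=n,\qquad \frac{(x,y,z)}{\sqrt n}\in\Omega,\qquad
s_q(\abs z)\equiv\alpha\bmod M
\]
equals $\p{\mu(\Omega)/M+o(1)}r_3(n)$.
\end{theorem}

The theorem applies to each of the three coordinates, which yields some
simultaneous conditions. For $q=M=2$, the mean number of coordinates having an
even sum of digits tends to $3/2$. Hence a proportion of at least $1/4-o(1)$ of
the solutions has two or more such coordinates. Likewise, if
$R_1,R_2,R_3\subseteq\ZZ/M\ZZ$ satisfy $\abs{R_1}+\abs{R_2}+\abs{R_3}>2M$, then
for a positive proportion of the solutions the three sums of digits lie in
$R_1$, $R_2$ and $R_3$ respectively.

\begin{theorem}\label{thm:roots}
Let $n>1$ be a fixed squarefree integer. Among the pairs $(d,z)$ such that
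\[
0\leq z<d\leq X,\qquad z^2\equiv n\bmod d,
\]
the proportion satisfying $s_q(z)\equiv\alpha\bmod M$ tends to $1/M$ as
$X\to\infty$.
\end{theorem}

Both theorems rest on an estimate in which no digits occur. Let $\psi$ be
either $\chi$ or the constant function $1$. For $m\geq1$, let $m^*$ be the odd
part of $m$ if $\psi=\chi$, and let $m^*=m$ if $\psi=1$. For a function $\Phi$
on $\RR$ we set
\[
D^\psi_\Phi(m)=\sum_{d\mid m^*}\psi(d)\,\Phi\p{\log\frac d{\sqrt{m^*}}}.
\]

\begin{proposition}\label{prp:main}
Let $n>1$ be squarefree, $N\geq\sqrt n$ and $0<\varepsilon<10^{-5}$. Assume
that $\lambda=\varepsilon\log N\geq 1$. Let $\Phi$ be a smooth function
supported in $[-2\lambda,2\lambda]$ such that $\abs\Phi\leq1$.
\begin{enumerate}[(i)]
\item If $(1+\abs t)\lvert\widehat\Phi(t)\rvert\leq\min(\lambda,1/\abs t)$ for
all $t$, then
\[
\sum_{0\leq z\leq N}\abs{D^\chi_\Phi\p{\lvert n-z^2\rvert}}
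\ll\varepsilon^{1/12}N\,L(1,\chi\chi_n).
\]
\item If
$(1+\abs t)\lvert\widehat\Phi(t)\rvert\leq\min(\lambda\abs t,1/(1+\abs t))$ for
all $t$, then
\[
\sum_{0\leq z\leq N}\abs{D^1_\Phi\p{\lvert n-z^2\rvert}}
\ll_n\varepsilon^{1/12}N.
\]
\end{enumerate}
\end{proposition}

The next section quotes three known results, proves three lemmas and ends with
an outline of the argument. In the last section we prove
Proposition~\ref{prp:main} and deduce the two theorems.

\section{Auxiliary results}

From now on $n>1$ is squarefree, $N\geq\sqrt n$ is sufficiently large, and
$m(z)=\lvert n-z^2\rvert$. Let $\rho(d)$ be the number of solutions of
$z^2\equiv n\bmod d$. This function is multiplicative. For odd $p$ and
$\nu\geq1$ we have $\rho(p^\nu)=1+\chi_n(p)$, except that $\rho(p^\nu)=0$ if
$p\mid n$ and $\nu\geq2$. Moreover $\rho(2^\nu)\leq4$. It follows that
$\rho(d_1d_2)\leq4\rho(d_1)\rho(d_2)$ for all $d_1,d_2$.

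Define $w(z)=1-1/M$ if $s_q(z)\equiv\alpha\bmod M$, and $w(z)=-1/M$ otherwise.
All we need to know about digits is the main theorem of~\cite{S20} (for
$q=M=2$) and of~\cite{T25} (in general).

\begin{lemma}[Spiegelhofer, Toumi]\label{lem:level}
For each $0<\varepsilon<1$ there is an $\eta>0$ such that
\[
\sum_{d\leq N^{1-\varepsilon}}\max_{\nu}\max_{I}
\Biggl\lvert\sum_{\substack{z\in I\\z\equiv\nu\bmod d}}w(z)\Biggr\rvert
\ll_{q,M,\varepsilon}N^{1-\eta},
\]
where $I$ runs through the subintervals of $[0,N]$.
\end{lemma}

By partial summation and the divisor bound, the total is still
$O_{q,M,\varepsilon}(N^{1-\eta/2})$ if we take $O(\tau(d))$ residue classes for
each $d$, and multiply $w$ in each class by a function whose supremum and total
variation are $O(1)$. We will apply the lemma in this form.

\begin{lemma}[Duke, Friedlander, Iwaniec]\label{lem:DFI}
Let $h,\ell\geq1$ be integers and $C\geq1$. Let $f$ be smooth, supported in
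$[C,2C]$, and such that $\abs{f(x)}\leq1$ and $x^2\abs{f''(x)}\leq1$. Then
\[
\sum_{c\equiv0\bmod\ell}f(c)
\sum_{\substack{\nu\bmod c\\\nu^2\equiv n\bmod c}}\e\p{\frac{h\nu}c}
\ll h^{1/4}\p{C+h\sqrt n}^{3/4}n^{1/8-1/1331}.
\]
\end{lemma}

This is~\cite[Theorem~1.1]{DFI12}, which is stated for positive fundamental
discriminants. If $n\not\equiv1\bmod4$, we apply it to $4n$: the inner sum for
$(n,c,h)$ is half of the one for $(4n,4c,2h)$.

\begin{lemma}[Henriot]\label{lem:Henriot}
Let $N=\sqrt n$, and let $f$ be multiplicative with $0\leq f\leq\tau$. Then
\[
\sum_{0\leq z\leq N}f(m(z))
\ll N\exp\Biggl(\sum_{p\leq N}\frac{\rho(p)(f(p)-1)}p\Biggr).
\]
\end{lemma}

This follows from~\cite[Corollary~2]{He12}, applied to the polynomial $X^2-n$
on dyadic intervals between $N^{1/2}$ and $N$. The local factor at an odd prime
$p\mid n$ is $1+f(p)/p$, and the integers $z\leq N^{1/2}$ are covered by the
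divisor bound.

We now turn to sums over primes. For $j\geq0$ set
\[
t_j=\frac{2^j}{\log N},\qquad y_j=\exp(1/t_j)=N^{2^{-j}}.
\]
The real line is partitioned into the sets $J_0=\{t:\abs t\leq2t_0\}$ and
$J_j=\{t:t_j<\abs t\leq2t_j\}$ for $j\geq1$.

\begin{lemma}\label{lem:primes}
Let $\xi\in\{\chi,\chi_n,\chi\chi_n\}$, $j\geq0$ and $t\in J_j$. Then
\begin{align}
\Biggl\lvert\sum_{y_j<p\leq N}\frac{\xi(p)}p\Biggr\rvert
&\leq\log(j+2)+O(1),\label{eqn:primes_1}\\
\sum_{y_j<p\leq N}\frac{\xi(p)\cos(t\log p)}p
&\leq\log(j+2)+O(1).\label{eqn:primes_2}
\end{align}
The estimate~\eqref{eqn:primes_2} also holds for $\xi=1$.
\end{lemma}

\begin{proof}
By~\cite[Theorem~1.1]{O26}, no Dirichlet $L$-function vanishes in
$\mathrm{Re}\,s>7/8$. For our three nonprincipal characters, the explicit
formula therefore gives $\sum_{p\leq x}\xi(p)\log p\ll x^{7/8}\log^2(nx)$. Set
$Z=((2+\abs t)\log N)^{20}$. Partial summation yields
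\begin{equation}\label{eqn:tail}
\sum_{x_1<p\leq x_2}\xi(p)p^{it-1}\ll1
\qquad\text{for }t\in\RR\text{ and }Z\leq x_1\leq x_2.
\end{equation}
Let $\abs t\leq2t_j$, which includes $t=0$. If $y_j\geq Z$, we are done.
Otherwise $\log N<2^j\log Z\ll2^j(j+1+\log\log N)$. This forces
$\log\log N\ll j+1$ and hence $\log Z\ll j+1$. The primes up to $Z$ then
contribute at most $\log(j+2)+O(1)$.

Now let $\xi=1$. For $j=0$ the sum is empty. For $j\geq1$ we subtract
$\sum_{p\leq y_j}\cos(t\log p)/p=\log(1+1/t_j)+O(1)$ from
\begin{align*}
\sum_{p\leq N}\frac{\cos(t\log p)}p
&=\log\abs{\zeta\p{1+1/\log N+it}}+O(1)\\
&\leq\log\p{1/\abs t+\log(2+\abs t)}+O(1),
\end{align*}
and use $\abs t>t_j$ and $\log(2+\abs t)\ll j+1$.
\end{proof}

If the constants may depend on $n$, the lemma does not require~\cite{O26}. For
$\abs t\leq2$ it then follows from the prime number theorem in progressions.
For $\abs t>2$ we have $y_j<3$, and~\eqref{eqn:primes_2} follows from
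$L(1+1/\log N+it,\xi)\ll_n\log\abs t$.

The next lemma shows that, once a small factor $a$ of $m(z)$ is fixed, the
divisors of the cofactor do not concentrate at any point of the logarithmic
scale near the middle. We define
\[
A=N^{1/20000},\qquad
V=\exp\Biggl(-\sum_{p\leq N}\frac{\rho(p)}p\Biggr),\qquad
\beta(a)=\rho(a)\exp\Biggl(\sum_{p\mid a}\frac2p\Biggr).
\]
The function $\beta$ is multiplicative and bounded on prime powers, and
$\beta(p)=\rho(p)+O(1/p)$.

\begin{lemma}\label{lem:sieve}
Let $1\leq a\leq A$, $2\leq Y\leq\sqrt A$ and $\abs k\leq2\log A$. Set
$U=\log N/\log Y$. Consider the pairs $(z,v)$ such that $0\leq z\leq N$,
$m(z)\geq N^2/A$, $m(z)=ab$ for an integer $b$ without prime factors $p\leq Y$,
and
\[
v\mid b,\qquad k\leq\log\p{v/\sqrt b}\leq k+1.
\]
The number of these pairs is
\[
\ll\frac{NV}{\log N}\,\frac{\beta(a)}a\,U^4+NA^{-15}.
\]
\end{lemma}

\begin{proof}
We use smooth sieve weights of Goldston--Y\i ld\i r\i m type, as
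in~\cite[Appendix~D]{GT10}. Fix a smooth real function $\omega$ supported in
$[-1,1]$ with $\omega(0)=1$. Let $\Pi$ be the product of the primes $p\leq Y$
and set
\[
\theta(v)=\Biggl(\sum_{d\mid\gcd(v,\Pi)}\mu_0(d)\,
\omega\p{\frac{\log d}{\log Y}}\Biggr)^2,
\]
where $\mu_0$ is the M\"obius function. Then $\theta\geq0$, and $\theta(v)=1$
if $\gcd(v,\Pi)=1$. We can write
$\omega(x)=\int K(t)\exp(-(1+it)x)\,\mathrm dt$ with a Schwartz function $K$.
Inserting this and applying the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eqn:theta}
\theta(v)\ll\int\abs{K(t)}\prod_{p\mid\gcd(v,\Pi)}\kappa_t(p)\,\mathrm dt,
\qquad
\kappa_t(p)=\min\p{2,\frac{(1+\abs t)\log p}{\log Y}}^2.
\end{equation}
Splitting at $p=Y^{1/(1+\abs t)}$ shows that
\begin{equation}\label{eqn:kappa}
\sum_{p\leq Y}\frac{\kappa_t(p)}p\leq4\log(2+\abs t)+O(1).
\end{equation}

Cover $[0,N]$ by $O(A^2)$ intervals $[z_0,z_0+H]$, where $H=N/A^2$ and
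$0\leq z_0\leq N$. On each of them $m(z)$ varies by $O(N^2/A^2)$, so the
admissible values of $\sqrt b$ differ by a bounded factor. They lie in
$[N/A,N]$. Fix a Schwartz function $F\geq0$ such that $F\geq1$ on $[0,1]$ and
$\widehat F$ is supported in $[-1,1]$. Fix also a smooth $G\geq0$, supported in
$[1,2]$, such that $G\geq1$ on $[5/4,7/4]$. The number of pairs belonging to
one interval is bounded by $O(1)$ sums of the form
\[
T=\sum_{v}G\p{\frac vE}\theta(v)
\sum_{\substack{z\in\ZZ\\av\mid m(z)}}F\p{\frac{z-z_0}H}
\theta\p{\frac{m(z)}{av}},
\]
where $NA^{-3}\ll E\ll NA^2$.

We expand both factors $\theta$. This gives at most $Y^4\leq A^2$ terms with
bounded coefficients. Each term imposes conditions $\ell_1\mid v$ and
$av\ell_2\mid m(z)$, where $\ell_1,\ell_2\leq A$. Set $c=av\ell_2$ and
$C=aE\ell_2\leq NA^5$. By Poisson summation the term equals
\[
\sum_{c\equiv0\bmod a\ell_1\ell_2}G\p{\frac cC}\frac Hc
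\sum_{h\in\ZZ}\widehat F\p{\frac{2\pi hH}c}
\sum_{\substack{\nu\bmod c\\\nu^2\equiv n\bmod c}}\e\p{\frac{h(\nu-z_0)}c}.
\]
Only $\abs h\leq C/H\leq A^7$ can contribute. For these $h$ we have
$\abs{hz_0}/C\leq A^2$, so that the function
\[
f(c)=G(c/C)\,(C/c)\,\widehat F(2\pi hH/c)\e(-hz_0/c)
\]
satisfies $\abs{f(c)}+c^2\abs{f''(c)}\ll A^4$. By Lemma~\ref{lem:DFI} and the
symmetry $\nu\mapsto-\nu$, the frequencies $h\neq0$ contribute
\[
\ll A^4\cdot A^7N^{3/4}\cdot N^{1/4-2/1331}\leq NA^{-19}.
\]
Summed over all terms and all intervals, this is $O(NA^{-15})$.

The frequencies $h=0$ add up to
\begin{equation}\label{eqn:zero_frequency}
\widehat F(0)H\sum_vG(v/E)\,\theta(v)\,\mathcal M(v),
\end{equation}
where $\mathcal M(v)$ is the mean value of the periodic function of $z$ that
equals $\theta(m(z)/(av))$ if $av\mid m(z)$ and $0$ otherwise. Assume that
$\rho(av)\neq0$, and condition on $av\mid m(z)$. By the Chinese Remainder
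Theorem, the events $p\mid m(z)/(av)$ are then independent. Their probabilities
$\gamma_p=\rho(avp)/(p\rho(av))$ satisfy $\gamma_p\leq2/p$, and
$\gamma_p=\rho(p)/p$ if $p\nmid av$. From~\eqref{eqn:theta}
and~\eqref{eqn:kappa} we obtain
\begin{align*}
\mathcal M(v)
&\ll\frac{\rho(av)}{av}\int\abs{K(t)}
\prod_{p\leq Y}\p{1-\gamma_p+\gamma_p\kappa_t(p)}\,\mathrm dt\\
&\ll\frac{\beta(a)\beta(v)}{av}
\exp\Biggl(-\sum_{p\leq Y}\frac{\rho(p)}p\Biggr)
\ll\frac{\beta(a)\beta(v)}{av}\,U^2V.
\end{align*}
A nonnegative multiplicative function $g$ that is $O(1)$ on prime powers
satisfies $\sum_{v\leq x}g(v)\ll(x/\log x)\exp(\sum_{p\leq x}g(p)/p)$,
see~\cite[Theorem~01]{HT88}. Together with~\eqref{eqn:theta}
and~\eqref{eqn:kappa}, this gives
\[
\sum_{E\leq v\leq2E}\frac{\theta(v)\beta(v)}v
\ll\frac{U^2}{\log N}\int\abs{K(t)}(2+\abs t)^8\,\mathrm dt
\ll\frac{U^2}{\log N}.
\]
Hence~\eqref{eqn:zero_frequency} is $O(HVU^4\beta(a)/(a\log N))$. Summation
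over the intervals completes the proof.
\end{proof}

The last lemma provides the saving. For $a\leq\sqrt A$ let $Y(a)=\sqrt A$. For
$\sqrt A<a\leq A$, let $Y(a)$ be the minimum of $\sqrt A$ and the largest prime
factor of $a$. We set $U(a)=\log N/\log Y(a)$ and
\begin{gather*}
\sigma(a,t)=\sum_{d\mid a}\psi(d)d^{it},\qquad
S_j(a)=\Biggl(\frac1{t_j}\int_{J_j}\abs{\sigma(a,t)}^2\,\mathrm dt\Biggr)^{1/2},
\\
P(y)=\exp\Biggl(\sum_{p\leq y}\frac{\rho(p)\psi(p)}p\Biggr).
\end{gather*}

\begin{lemma}\label{lem:mean}
For all $j\geq0$ we have
\[
V\sum_{a\leq A}\frac{\beta(a)}a\,U(a)^4S_j(a)
\ll(j+2)^2\,2^{(\sqrt2-1)j}P(y_j).
\]
\end{lemma}

\begin{proof}
Let $g$ be the positive multiplicative function given by
\[
g(p)=\begin{cases}1+\psi(p)+t_j\log p&\text{if }p\leq y_j,\\
\sqrt2&\text{if }p>y_j,\end{cases}
\]
and $g(p^\nu)=1$ for $\nu\geq2$. By the Cauchy--Schwarz inequality, the sum
over $a$ is at most $(T_1T_2)^{1/2}$, where
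\[
T_1=\sum_{a\leq A}\frac{\beta(a)g(a)}a\,U(a)^8,\qquad
T_2=\sum_{a\leq A}\frac{\beta(a)S_j(a)^2}{a\,g(a)}.
\]
Set
\[
Q=\exp\Biggl(\sum_{p\leq y_j}\frac{\rho(p)(1+\psi(p))}p
+\sqrt2\sum_{y_j<p\leq N}\frac{\rho(p)}p\Biggr).
\]
Since $\sum_{p\leq y_j}t_j(\log p)/p\ll1$, we have
$\exp(\sum_{p\leq N}\beta(p)g(p)/p)\ll Q$.

We first show that $T_1\ll Q$. The terms with $Y(a)=\sqrt A$ have $U(a)\ll1$,
and the Euler product bounds them by $O(Q)$. Among the other terms, consider
those with $2^i\leq U(a)<2^{i+1}$. They satisfy $a>\sqrt A$, and all prime
factors of $a$ are at most $Y=N^{2^{-i}}$. In particular $Y\geq2$. We insert
the factor $(a/\sqrt A)^\delta\geq1$, where $\delta=1/(4\log Y)<2/5$. As
$p^\delta=1+O(\log p/\log Y)$ for $p\leq Y$, the Euler product over $p\leq Y$
is still $O(Q)$. These terms therefore contribute
\[
\ll2^{8i}A^{-\delta/2}Q=2^{8i}\exp(-2^i/160000)\,Q,
\]
and the sum over $i$ is $O(Q)$.

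In order to bound $T_2$, let $t\in J_j$. For $p\leq y_j$ we have
$\abs{\sigma(p,t)}\leq1+\psi(p)+2t_j\log p$, and hence
\[
\abs{\sigma(p,t)}^2/g(p)\leq1+\psi(p)+4t_j\log p.
\]
For odd $p>y_j$ we have
\[
\abs{\sigma(p,t)}^2/g(p)=\sqrt2\,\p{1+\psi(p)\cos(t\log p)}.
\]
The prime $2$ and the higher prime powers contribute a bounded factor to the
Euler product. Since $\rho(p)\psi(p)=\psi(p)+\psi(p)\chi_n(p)$ for odd $p$, two
applications of~\eqref{eqn:primes_2} give $T_2\ll(j+2)^{2\sqrt2}Q$.

Finally, by~\eqref{eqn:primes_1},
\[
VQ=P(y_j)\exp\Biggl((\sqrt2-1)\sum_{y_j<p\leq N}\frac{\rho(p)}p\Biggr)
\ll P(y_j)\p{2^j(j+2)}^{\sqrt2-1}.
\]
The lemma follows, as $2\sqrt2-1<2$.
\end{proof}

\noindent
\textbf{Idea of the proof of Proposition~\ref{prp:main}.}
We factor $m(z)=ab$, where $a\leq A$ collects the smallest primes. Then
$D^\psi_\Phi(m(z))$ is a sum of values of a function $\Phi_a$ that depends only
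on $a$, taken at the logarithms of the divisors of $b$. By
Lemma~\ref{lem:sieve} these points are spread out. We may therefore work with
the integral of $\abs{\Phi_a}$ instead of its maximum. This integral is bounded
by Plancherel's formula. At frequencies $t\in J_j$, each prime $p>y_j$ dividing
$a$ contributes a factor $\sqrt2$ in quadratic mean, rather than $2$.
Altogether these primes cost about $2^{(\sqrt2-1)j}$, while Plancherel's
formula gains $2^{-j/2}$. Since $\sqrt2<3/2$, large $j$ contribute little.
Small $j$ contribute little because of the hypotheses on $\widehat\Phi$.

\section{Proof of the theorems}

\begin{proof}[Proof of Proposition~\ref{prp:main}]
Since $\varepsilon\geq1/\log N$, we may assume that $N$ is large. For
$0\leq z\leq N$ we have $1\leq m(z)\leq N^2$, and so
$\lvert D^\psi_\Phi(m(z))\rvert\leq\tau(m(z))\ll A^{1/20}$.

We discard the $O(NA^{-1/2})$ integers $z$ such that $m(z)<N^2/A$. We also
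discard those for which $m(z)$ is divisible by a prime power $p^\nu>\sqrt A$
with $p\leq\sqrt A$. The least such power of $p$ satisfies $\nu\geq2$ and
$p^\nu\leq A$, so the number of these $z$ is
\[
\ll N\sum_p\min\p{p^{-2},A^{-1/2}}\ll NA^{-1/4}.
\]
The discarded integers contribute $O(NA^{-1/5})$.

For the remaining $z$ we use the factorization of Erd\H os~\cite{E52}. Write
$m(z)=p_1^{\nu_1}p_2^{\nu_2}\cdots$ with $p_1<p_2<\cdots$. Let $a$ be the
longest initial product of these prime powers that is at most $A$, and let
$b=m(z)/a$. If $a\leq\sqrt A$, the next prime power exceeds $\sqrt A$, and
therefore so does its prime. In all cases $b$ is coprime to $a$ and has no
prime factor $p\leq Y(a)$. In particular $b$ is odd. It follows that
\[
D^\psi_\Phi(m(z))=\sum_{v\mid b}\psi(v)\,\Phi_a\p{\log\frac v{\sqrt b}},
\qquad
\Phi_a(u)=\sum_{d\mid a^*}\psi(d)\,\Phi\p{u+\log\frac d{\sqrt{a^*}}}.
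\]
As $2\lambda\leq\log A$, the function $\Phi_a$ is supported in
$\abs u\leq\frac32\log A$. We apply Lemma~\ref{lem:sieve} with $Y=Y(a)$. Its
second term contributes $O(NA^{-12})$ in total, since
$\abs{\Phi_a}\leq\tau(a)$. We obtain
\begin{multline}\label{eqn:after_sieve}
\sum_{0\leq z\leq N}\bigl\lvert D^\psi_\Phi(m(z))\bigr\rvert\\
\ll NA^{-1/5}+\frac{NV}{\log N}\sum_{a\leq A}\frac{\beta(a)}a\,U(a)^4
\sum_{k\in\ZZ}\max_{k\leq u\leq k+1}\abs{\Phi_a(u)}.
\end{multline}

The sum over $k$ is at most $\int(\abs{\Phi_a}+\abs{\Phi_a'})$. Moreover
$\lvert\widehat{\Phi_a}(t)\rvert
=\lvert\widehat\Phi(t)\rvert\abs{\sigma(a,t)}$. Set
\[
B_j=\sup_{t\in J_j}\,(1+\abs t)\lvert\widehat\Phi(t)\rvert.
\]
By the Cauchy--Schwarz inequality and Plancherel's formula, the sum over $k$ is
\begin{align*}
&\ll(\log N)^{1/2}\p{\int(1+t^2)\lvert\widehat\Phi(t)\rvert^2
\abs{\sigma(a,t)}^2\,\mathrm dt}^{1/2}\\
&\leq(\log N)^{1/2}\sum_{j\geq0}t_j^{1/2}B_jS_j(a)
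=\log N\sum_{j\geq0}2^{-j/2}t_jB_jS_j(a).
\end{align*}
We insert this into~\eqref{eqn:after_sieve} and use Lemma~\ref{lem:mean}, which
gives
\begin{equation}\label{eqn:general}
\sum_{0\leq z\leq N}\bigl\lvert D^\psi_\Phi(m(z))\bigr\rvert
\ll NA^{-1/5}+N\sum_{j\geq0}(j+2)^2\,2^{(\sqrt2-3/2)j}\,t_jB_jP(y_j).
\end{equation}

Note that $\lambda t_j=2^j\varepsilon$. In case~(i) we therefore have
$t_jB_j\leq\min(2^j\varepsilon,1)$. By~\eqref{eqn:primes_1}
and~\eqref{eqn:tail},
\begin{equation}\label{eqn:L_value}
P(y_j)\ll(j+2)^2P(N),\qquad P(N)\asymp L(1,\chi\chi_n).
\end{equation}
In case~(ii) we have $P(y_j)\ll_n1+1/t_j$. Distinguishing between $t_j\leq1$
and $t_j>1$, we get
\[
t_jB_jP(y_j)\ll_n(1+t_j)B_j\ll\min(2^j\varepsilon,1).
\]
Since $3/2-\sqrt2>1/12$, both cases lead to the sum
\[
\sum_{j\geq0}2^{-j/12}\min(2^j\varepsilon,1)\ll\varepsilon^{1/12}.
\]
The term $NA^{-1/5}$ in~\eqref{eqn:general} is absorbed, because
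$\varepsilon\geq1/\log N$ and $P(N)\gg(\log N)^{-2}$. In case~(ii) the
constants may depend on $n$, so that~\cite{O26} is not needed there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $N=\sqrt n$ and $\psi=\chi$. Gauss's formula for $r_3(n)$, the class number
formula and~\eqref{eqn:L_value} give
\begin{equation}\label{eqn:r3}
r_3(n)\asymp N\,L(1,\chi\chi_n)\asymp NP(N)\gg N(\log N)^{-2}.
\end{equation}
An integer $m\geq1$ has $4r(m)$ representations as a sum of two squares, where
$r(m)=\sum_{d\mid m}\chi(d)$. We claim that
\begin{equation}\label{eqn:claim}
\sum_{z\in I}w(z)\,r(m(z))=o(r_3(n)),
\end{equation}
uniformly for intervals $I\subseteq[0,N]$.

Fix a smooth nonincreasing function $\Theta$ such that $\Theta(u)=1$ for
$u\leq-1$ and $\Theta(u)+\Theta(-u)=1$ for all $u$. Pairing the divisors $d$
and $m^*/d$, we see that
\[
r(m)=\p{1+\chi(m^*)}D^\chi_\Theta(m).
\]
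Fix $0<\varepsilon<10^{-5}$, let $\lambda=\varepsilon\log N$, and write
$\Theta=\Theta_1+\Phi$, where $\Theta_1(u)=\Theta(u+\lambda)$. Then $\Phi$ is
supported in $[-\lambda-1,1]$ and
\[
\widehat\Phi(t)=\frac{1-\exp(i\lambda t)}{it}\,\widehat{\Theta'}(t).
\]
For large $n$, a constant multiple of $\Phi$ therefore satisfies the hypotheses
of Proposition~\ref{prp:main}~(i). By~\eqref{eqn:r3}, the contribution of
$\Phi$ to~\eqref{eqn:claim} is $O(\varepsilon^{1/12}r_3(n))$.

The contribution of $\Theta_1$ equals
\[
2\sum_{i\geq0}\ \sum_{d\text{ odd}}\chi(d)
\sum_{\substack{z\in I,\ d\mid m(z)\\m(z)\equiv2^i\bmod2^{i+2}}}
w(z)\,\Theta_1\Biggl(\log\frac d{\sqrt{m(z)/2^i}}\Biggr).
\]
The terms with $2^i>N^{\varepsilon/2}$ involve $O(N^{1-\varepsilon/2})$
integers $z$, and contribute $O_\varepsilon(N^{1-\varepsilon/3})$. In the other
terms only $d\leq3N^{1-\varepsilon}$ can occur, so that
$2^{i+2}d\leq N^{1-\varepsilon/3}$ for large $n$. Distinct pairs $(i,d)$ give
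distinct moduli $2^{i+2}d$. For each of them $z$ runs through at most
$16\rho(d)$ residue classes, and the factor $\Theta_1$ is bounded and monotone
in $z$. By Lemma~\ref{lem:level} these terms save a power of $N$. Letting first
$n\to\infty$ and then $\varepsilon\to0$, we obtain~\eqref{eqn:claim}.

It remains to take the angle of $x+iy$ into account. Here we follow the
argument used for typical circles, see Erd\H os and Hall~\cite{EH99}. The sum
of $\exp(ik\arg(x+iy))$ over $x^2+y^2=m$ vanishes unless $4\mid k$. For fixed
$k\neq0$ divisible by $4$, denote its absolute value by $4f_k(m)$. The function
$f_k$ is multiplicative and $0\leq f_k\leq r$. For $p\equiv1\bmod4$ we have
$f_k(p)=2\abs{\cos k\vartheta_p}$, where $\vartheta_p$ is the argument of a
Gaussian prime dividing $p$.

Let $\Lambda$ be the sum of $1/p$ over $\exp(\sqrt{\log N})<p\leq N$, so that
$\Lambda\to\infty$. By~\eqref{eqn:tail}, the sum of $\rho(p)r(p)/p$ over this
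range is $\Lambda+O(1)$. By Hecke's equidistribution theorem for Gaussian
primes, the primes $p\equiv1\bmod4$ such that
$\abs{\cos k\vartheta_p}>\cos(\pi/8)$ have density $1/8$ among all primes. As
$\rho(p)r(p)\leq4$, they contribute at most $(1/2+o(1))\Lambda$. All other odd
primes satisfy $f_k(p)\leq r(p)\cos(\pi/8)$. Hence Lemma~\ref{lem:Henriot}
and~\eqref{eqn:r3} yield
\begin{equation}\label{eqn:angles}
\sum_{0\leq z\leq N}f_k(m(z))
\ll NP(N)\exp\Biggl(-\sum_{p\leq N}\frac{\rho(p)(r(p)-f_k(p))}p\Biggr)
=o(r_3(n)).
\end{equation}

A continuous function $F$ on the unit sphere can be approximated uniformly by
finite sums of functions $F_k(z)\exp(ik\arg(x+iy))$, where the $F_k$ are step
functions. By~\eqref{eqn:claim} for $k=0$ and~\eqref{eqn:angles} for $k\neq0$,
together with the symmetry $z\mapsto-z$, we get
\[
\sum_{x^2+y^2+z^2=n}w(\abs z)\,F\p{\frac{(x,y,z)}{\sqrt n}}=o(r_3(n)).
\]
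Duke's theorem~\cite{D88} states that the same sum without the factor $w$
equals $(\int F\,\mathrm d\mu+o(1))\,r_3(n)$. Since $w+1/M$ is the indicator
function of the digital condition, the measures that count the solutions
satisfying this condition, divided by $r_3(n)$, converge weakly to $\mu/M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Let $N=X$ and $\psi=1$. We first show that
\begin{equation}\label{eqn:claim_2}
\sum_{z\in I}w(z)\,D^1_\varphi(m(z))=o(X)
\end{equation}
for each fixed smooth $\varphi$ of compact support, uniformly for intervals
$I\subseteq[0,X]$. Fix a smooth function $\varphi_0$ of integral $1$, supported
in $[-2,-1]$. With $\lambda=\varepsilon\log X$ we write
\[
\varphi=\varphi_1+\Phi,\qquad
\varphi_1(u)=\widehat\varphi(0)\,\lambda^{-1}\varphi_0(u/\lambda).
\]
Then $\widehat\Phi(t)=\widehat\varphi(t)
-\widehat\varphi(0)\widehat{\varphi_0}(\lambda t)
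\ll_\varphi\min(\lambda\abs t,(1+\abs t)^{-2})$. By
Proposition~\ref{prp:main}~(ii), the contribution of $\Phi$
to~\eqref{eqn:claim_2} is $O_{n,\varphi}(\varepsilon^{1/12}X)$ for large $X$.

The function $D^1_{\varphi_1}(m(z))$ involves only divisors
$d\leq X^{1-\varepsilon}$. For each $d$, the integer $z$ runs through $\rho(d)$
residue classes. The weight $\varphi_1(\log(d/\sqrt{m(z)}))$ has supremum and
total variation $O_\varphi(1)$, since $m(z)$ is monotone on either side of
$\sqrt n$. By Lemma~\ref{lem:level}, the contribution of $\varphi_1$ is $o(X)$.
As $\varepsilon$ can be taken arbitrarily small, \eqref{eqn:claim_2} follows.

The number of pairs in the theorem is $\sum_{d\leq X}\rho(d)\sim c_nX$ for some
$c_n>0$, and the fractions $z/d$ are uniformly distributed in $[0,1)$
by~\cite{H63,H64}. Fix $\delta>0$. It follows that the pairs satisfying one of
\[
z\leq\delta X,\qquad z\geq(1-\delta)d,\qquad d\geq(1-\delta)X
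\]
number $O_n(\sqrt\delta X)$ for large $X$. Indeed, the first condition implies
$d\leq\sqrt\delta X$ or $z/d\leq\sqrt\delta$.

To a pair with $d\mid m(z)$ we attach the point
$(z/X,\log(d/\sqrt{m(z)}))$. For $z\gg X$ we have $\sqrt{m(z)}\sim z$. The
remaining pairs thus give points in a fixed compact subset of the open set
\[
R=\{(x,u):0<x<1,\ 0<u<-\log x\}.
\]
Conversely, for large $X$, a pair whose point lies in a given compact subset of
$R$ satisfies $0\leq z<d\leq X$. Choose a continuous function $0\leq F\leq1$ of
compact support in $R$ that equals $1$ at the points of the remaining pairs. It
can be approximated uniformly by finite sums of products of the indicator
function of an interval in $x$ and a smooth function of $u$, all supported in
one compact subset of $R$. By~\eqref{eqn:claim_2}, the sum of $w(z)F$ over all
pairs is $o(X)$. Hence the sum of $w(z)$ over the pairs in the theorem is
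$O_n(\sqrt\delta X)+o(X)$. Letting $\delta\to0$ finishes the proof.
\end{proof}

\begin{remark}
The digits entered only through Lemma~\ref{lem:level}. The estimates
\eqref{eqn:claim} and~\eqref{eqn:claim_2} therefore hold for every bounded
sequence $w$ satisfying the conclusion of that lemma. The restriction to
squarefree $n$ comes from Lemma~\ref{lem:DFI} and from the bounds for $\rho$.
Our method relies on the divisor sum for the number of representations by
$x^2+y^2$, and for this reason it treats one coordinate at a time. We have not
proved that the sums of digits of two or three coordinates are jointly
equidistributed. In particular, it remains open whether every large squarefree
$n\not\equiv7\bmod8$ is the sum of the squares of three integers that all have
an even binary sum of digits.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BB05}
V.~Blomer and J.~Br\"udern, \emph{A three squares theorem with almost primes},
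Bull. London Math. Soc., 37 (2005), pp.~507--513.

\bibitem{BT12}
R.~de la Bret\`eche and G.~Tenenbaum, \emph{Oscillations localis\'ees sur les
diviseurs}, J. Lond. Math. Soc. (2), 85 (2012), pp.~669--693.

\bibitem{D88}
W.~Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass
forms}, Invent. Math., 92 (1988), pp.~73--90.

\bibitem{DFI12}
W.~Duke, J.~B. Friedlander and H.~Iwaniec, \emph{Weyl sums for quadratic
roots}, Int. Math. Res. Not. IMRN, 2012, no.~11, pp.~2493--2549; erratum,
pp.~2646--2648.

\bibitem{E52}
P.~Erd\H os, \emph{On the sum $\sum_{k=1}^xd(f(k))$}, J. London Math. Soc., 27
(1952), pp.~7--15.

\bibitem{EH99}
P.~Erd\H os and R.~R. Hall, \emph{On the angular distribution of Gaussian
integers with fixed norm}, Discrete Math., 200 (1999), pp.~87--94.

\bibitem{FM96}
\'E.~Fouvry and C.~Mauduit, \emph{Sommes des chiffres et nombres presque
premiers}, Math. Ann., 305 (1996), pp.~571--599.

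\bibitem{G68}
A.~O. Gelfond, \emph{Sur les nombres qui ont des propri\'et\'es additives et
multiplicatives donn\'ees}, Acta Arith., 13 (1968), pp.~259--265.

\bibitem{GT10}
B.~Green and T.~Tao, \emph{Linear equations in primes}, Ann. of Math. (2), 171
(2010), pp.~1753--1850.

\bibitem{HT88}
R.~R. Hall and G.~Tenenbaum, \emph{Divisors}, Cambridge Tracts in Mathematics
90, Cambridge University Press, 1988.

\bibitem{He12}
K.~Henriot, \emph{Nair--Tenenbaum bounds uniform with respect to the
discriminant}, Math. Proc. Cambridge Philos. Soc., 152 (2012), pp.~405--424;
erratum, 157 (2014), pp.~375--377.

\bibitem{H63}
C.~Hooley, \emph{On the number of divisors of quadratic polynomials}, Acta
Math., 110 (1963), pp.~97--114.

\bibitem{H64}
C.~Hooley, \emph{On the distribution of the roots of polynomial congruences},
Mathematika, 11 (1964), pp.~39--49.

\bibitem{H79}
C.~Hooley, \emph{On a new technique and its applications to the theory of
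numbers}, Proc. London Math. Soc. (3), 38 (1979), pp.~115--151.

\bibitem{I87}
H.~Iwaniec, \emph{Fourier coefficients of modular forms of half-integral
weight}, Invent. Math., 87 (1987), pp.~385--401.

\bibitem{MR09}
C.~Mauduit and J.~Rivat, \emph{La somme des chiffres des carr\'es}, Acta Math.,
203 (2009), pp.~107--148.

\bibitem{MR10}
C.~Mauduit and J.~Rivat, \emph{Sur un probl\`eme de Gelfond: la somme des
chiffres des nombres premiers}, Ann. of Math. (2), 171 (2010), pp.~1591--1646.

\bibitem{O26}
OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane
$\mathrm{Re}\,s>7/8$}, preprint, September 2026, github.com/openai/math.

\bibitem{S20}
L.~Spiegelhofer, \emph{The level of distribution of the Thue--Morse sequence},
Compos. Math., 156 (2020), pp.~2560--2587.

\bibitem{TT05}
J.~M. Thuswaldner and R.~F. Tichy, \emph{Waring's problem with digital
restrictions}, Israel J. Math., 149 (2005), pp.~317--344.

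\bibitem{T25}
N.~Toumi, \emph{The level of distribution of the sum-of-digits function in
arithmetic progressions}, arXiv:2504.02784, 2025.

\end{thebibliography}

\end{document}
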